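\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\len}{len}
\newcommand{\arr}[1]{\xrightarrow{\,#1\,}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\tr}{\,|\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{note}{Note}[section]
\newtheorem{example}{Example}[section]
\newtheorem{problem}{Problem}[section]

\begin{document}

\begin{abstract}
A {\em clique} of a graph is a set of pairwise adjacent vertices. Erd\H{o}s and Hajnal asked for a graph without uncountable cliques in which every colouring of the edges with countably many colours has an infinite monochromatic clique. Shelah showed that the existence of such a graph is consistent. This article constructs one in ZFC, as the Gaifman graph of a Henson type homogeneous structure. More generally, for every infinite cardinal $\theta$ and every $r\geq 2$ there is an $r$-uniform hypergraph without cliques of size $\theta^+$ in which every colouring of the edges with $\theta$ colours has a monochromatic clique of size $\theta$.
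\end{abstract}

\title[Colouring edges without large cliques]{Colouring the edges of homogeneous structures without large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Preliminaries}\label{sect:prelim}

This section fixes the notation and defines the structures to be coloured. The results are stated in Section~\ref{sect:intro}. We work in ZFC, and the proofs need only ordinals and elementary cardinal arithmetic. The vocabulary for relational structures is that of \cite{Sauer}.

The set of $r$-element subsets of $X$ is denoted by $[X]^r$. For $2\leq r<\omega$, an {\em $r$-graph} $\mathrm{G}$ is a set $G$ together with a subset of $[G]^r$, whose members are the {\em edges}. A graph is a 2-graph. A set $C\subseteq G$ is a {\em clique} if every member of $[C]^r$ is an edge. An $r$-graph is {\em ordered} if a well order of $G$ is given. Every clique then has an order type.

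\begin{defin}\label{defin:arrow}
Let $\alpha$ and $\beta$ be ordinals and let $\lambda\geq 1$ be a cardinal. For an ordered $r$-graph $\mathrm{G}$ write
\[
\mathrm{G}\to(\alpha)^r_\lambda
\]
if every colouring of the edges with $\lambda$ colours is constant on the edges of some clique of order type $\alpha$. Write $\beta\to(\alpha)^1_\lambda$ if every function from $\beta$ to $\lambda$ is constant on some set of order type $\alpha$.
\end{defin}

A {\em label order} is a non-empty set $T$ with a well founded strict partial order $\prec$. We will use non-zero ordinals, and sets of sequences ordered by proper extension.

\begin{defin}\label{defin:Tgraph}
Let $T$ be a label order. Consider structures with one binary relation for each $t\in T$. If $(x,y)$ is in the relation indexed by $t$, write $x\arr{t}y$ and call this an {\em arrow} with {\em label} $t$. Two elements are {\em adjacent} if there is an arrow between them. Such a structure is a {\em $T$-graph} if:
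\begin{enumerate}
\item There are no loops, and there is at most one arrow between any two elements.
\item Any three pairwise adjacent elements can be named $x,y,z$ so that, for some labels $t\prec t'$,
\[
x\arr{t}y,\qquad x\arr{t}z,\qquad y\arr{t'}z.
\]
\end{enumerate}
A $T$-graph is {\em ordered} if its domain is well ordered and every arrow goes from a smaller to a larger element.
\end{defin}

Edges, cliques and partition relations of a $T$-graph always refer to its Gaifman graph, that is, to the adjacency relation. An edge colouring is allowed to depend on the labels. The labels within a monochromatic clique are not prescribed.

Definition~\ref{defin:Tgraph} forbids only irreducible structures with at most three elements. Hence the $T$-graphs are closed under free amalgamation and under unions of chains. The homogeneous structures belonging to such classes are those of Henson type, see \cite{Henson}.

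\begin{fact}\label{fact:homog}
Every $T$-graph is an induced substructure of a homogeneous $T$-graph whose age is the class of all finite $T$-graphs.
\end{fact}

To see this, add a disjoint copy of every finite $T$-graph and then form a chain of length $\omega$. At each step list all isomorphisms between finite substructures, together with the partial isomorphisms carried over from the previous step. Extend each of them, by amalgamation, until its domain and range contain the current structure. The union of the chain is homogeneous. Fact~\ref{fact:homog} is needed only for the wording of Corollary~\ref{cor:EH}.

\subsection{The cliques of a $T$-graph}

\begin{lem}\label{lem:cliques}
Let $C$ be a clique of a $T$-graph. The arrows well order $C$. Let $C^-$ be the set of elements of $C$ which are not last in this order. For $x\in C^-$, all arrows from $x$ to later elements of $C$ have the same label $\ell_C(x)$. The function $\ell_C:C^-\to T$ is strictly increasing.
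\end{lem}
\begin{proof}
By Definition~\ref{defin:Tgraph} the arrows form a tournament on $C$ without cyclic triangles, hence a linear order. If $x<y<z$ in this order, then $x,y,z$ is the only possible naming in item (2). So the arrows from $x$ to $y$ and to $z$ have the same label, and $\ell_C$ is well defined. If $x<y$ are in $C^-$, apply item (2) with any $z>y$ to obtain $\ell_C(x)\prec\ell_C(y)$. As $T$ is well founded, $C^-$ is well ordered, and then so is $C$.
\end{proof}

\subsection{Types and saturation}

Let $\mathrm{U}$ be an ordered $T$-graph. A {\em type} of $\mathrm{U}$ is a pair $\langle A\tr p\rangle$ in which $A\subseteq U$ and $p$ is a partial function from $A$ to $T$ satisfying
\begin{equation}\label{eq:type}
x,y\in\dom(p)\ \text{ and }\ x\arr{t}y\quad\text{imply}\quad p(x)=t\prec p(y).
\end{equation}
The set $A$ may be infinite. Condition \eqref{eq:type} says exactly that we again have a $T$-graph after adding a new element $z$ with arrows $x\arr{p(x)}z$ for $x\in\dom(p)$. The {\em typeset} of $\langle A\tr p\rangle$ consists of the elements $z\in U$ which lie above every element of $A$ and receive from $A$ these arrows and no others.

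\begin{defin}\label{defin:saturated}
Let $\chi$ be an infinite cardinal. An ordered $T$-graph is {\em $\chi$-saturated} if the typeset of every type $\langle A\tr p\rangle$ with $|A|\leq\chi$ contains a set of more than $2^\chi$ pairwise non-adjacent elements.
\end{defin}

\begin{lem}\label{lem:saturated}
For every infinite cardinal $\chi\geq|T|$ there is a $\chi$-saturated ordered $T$-graph of size $(2^\chi)^+$.
\end{lem}
\begin{proof}
Let $U$ be the cardinal $(2^\chi)^+$. Since $|U|^\chi=|U|$, there is a list $(p_z\mid z\in U)$ of the partial functions from $U$ to $T$ with domain of size at most $\chi$ in which each of them occurs $|U|$ times. Define the arrows into $z$ by recursion on $z$. If $\dom(p_z)\subseteq z$ and $p_z$ satisfies \eqref{eq:type}, they are $x\arr{p_z(x)}z$ for $x\in\dom(p_z)$. Otherwise there are none. This gives an ordered $T$-graph.

Let $\langle A\tr p\rangle$ be a type with $|A|\leq\chi$. The set $A$ is bounded, so there are $|U|$ elements $z$ above $A$ with $p_z=p$. They belong to the typeset. They are pairwise non-adjacent, because all their lower neighbours lie in $A$.
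\end{proof}

\section{Introduction}\label{sect:intro}

A recurring question of partition theory is whether a partition property survives when cliques are forbidden. For colourings of vertices, Komj\'ath and R\"odl \cite{KomRo} proved that the countable triangle free homogeneous graph is indivisible, and El-Zahar and Sauer \cite{EZS} did the same for the $K_n$-free homogeneous graphs. Sauer \cite{Sauer} investigates this question for countable Henson type structures of any arity. He leaves aside colourings of substructures with more than one element. The present article deals with colourings of edges, for which we pass to uncountable structures.

The question for edges goes back to Erd\H{o}s and Hajnal \cite{EH}. Given cardinals $\theta$ and $\lambda$, is there a graph with no clique larger than $\theta$ in which every edge colouring with $\lambda$ colours has a monochromatic clique of size $\theta$? When both cardinals are finite the answer is positive. This is due to Folkman \cite{Folkman} for two colours, and to Ne\v{s}et\v{r}il and R\"odl \cite{NR76,NR77} for more colours and for hypergraphs. We will only be concerned with infinite $\theta$. The case $\theta=\lambda=\aleph_0$ is the second question of Problem~1174 in \cite{Bloom}.

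The closest earlier work is that of Shelah \cite{Shelah}, who showed by forcing that a positive answer is consistent. See also Komj\'ath and Shelah \cite{KS}. Statements of this kind need not be provable: by Hajnal and Komj\'ath \cite{HK} it is consistent that some graph of size $\aleph_1$ has no induced Ramsey graph for two colours. In ZFC, Hajnal \cite{Hajnal} proved the induced Ramsey theorem for finite graphs and infinitely many colours, with no restriction on the cliques. Todor\v{c}evi\'c \cite{Tod} proved partition theorems for the chains of non-special trees. We will see in Section~\ref{sect:necess} that the comparability graph of a tree cannot settle the case $\lambda=\theta$.

Our principal theorem settles all cases in which $\theta$ is infinite and $\lambda\leq\theta$.

\begin{thm}\label{thm:main}
Let $\theta$ be an infinite cardinal and let $2\leq r<\omega$. There is an ordered $r$-graph $\mathrm{G}$ without cliques of size $\theta^+$ such that every colouring of its edges with $\theta$ colours has a monochromatic clique of size $\theta$. Indeed, one of the colours has cliques of every order type less than $\theta^+$.
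\end{thm}

\begin{cor}\label{cor:EH}
There is a graph without uncountable cliques which is not the union of countably many graphs without infinite cliques. It can be chosen as the Gaifman graph of a homogeneous structure with free amalgamation in a binary language.
\end{cor}

The graphs in question are $T$-graphs. For an ordinal $\alpha\geq1$ and a cardinal $\lambda\geq1$, let $S(\alpha,\lambda)$ consist of the functions $s:\gamma\to\lambda$, with $\gamma$ an ordinal, for which every set $s^{-1}(\nu)$ has order type less than $\alpha$. This is a set, since $|\gamma|\leq|\alpha|\cdot\lambda$. Order it by proper extension.

\begin{thm}\label{thm:graphs}
Let $T$ be a label order which admits a strictly increasing function from $S(\alpha,\lambda)$ to $T$. Let $\mu$ be an infinite cardinal which is at least $|T|$, $|S(\alpha,\lambda)|$ and $\lambda$. Then every $2^{2^\mu}$-saturated ordered $T$-graph $\mathrm{U}$ satisfies $\mathrm{U}\to(\alpha+1)^2_\lambda$.
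\end{thm}

If $T$ is an ordinal, the hypothesis on $T$ is also necessary. The edge partition property of the structure is then equivalent to a vertex partition property of its labels.

\begin{thm}\label{thm:iff}
Let $\alpha,\beta\geq1$ be ordinals and $\lambda\geq 1$ a cardinal. For all sufficiently large $\chi$, a $\chi$-saturated ordered $\beta$-graph $\mathrm{U}$ satisfies $\mathrm{U}\to(\alpha+1)^2_\lambda$ if and only if $\beta\to(\alpha)^1_\lambda$.
\end{thm}

\begin{thm}\label{thm:restrictedER}
Let $\alpha\geq 1$, let $\beta\to(\alpha)^1_\lambda$ and let $2\leq r<\omega$. There is an ordered $r$-graph $\mathrm{G}$ without cliques of order type $\beta+r$ such that $\mathrm{G}\to(\alpha+(r-1))^r_\lambda$.
\end{thm}

For infinite $\lambda$ we may take $\alpha=\beta=\lambda^+$. The conclusion is then that of the Erd\H{o}s--Rado theorem \cite{ER}, a monochromatic clique of order type $\lambda^++(r-1)$. It is reached in an $r$-graph which has no longer clique at all.

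The method does not cover $\lambda>\theta$. See Example~\ref{ex:limit} and Problem~\ref{prob:open}.

The proof adapts the ramification and stepping up arguments of \cite{ER}. Using a tree of sequences which has no long chain is an idea of Kurepa, for which see \cite{Tod}. Listing all small functions in advance, so that one of them guesses the outcome of a construction, is a standard device, familiar from Shelah's black boxes. The step which makes these work together is Lemma~\ref{lem:twins}, applied to the structure of Section~\ref{sect:template}.

\section{A guide towards the proof of Theorem \ref{thm:main}}\label{sect:guide}

Take $r=2$ and $\theta=\aleph_0$. Let $T=S(\omega,\omega)$ be the tree of well ordered sequences of natural numbers in which every number occurs finitely often. It has size $2^{\aleph_0}$ and no uncountable chain.

First let the edges of a complete graph with more than $2^{\aleph_0}$ vertices be coloured with natural numbers. Let $A_\emptyset$ be the set of all vertices. Given a non-empty $A_s$ with $s\in T$, pick $x_s\in A_s$. Divide the remaining elements of $A_s$ into sets $A_{s^\frown\nu}$ according to the colour $\nu$ of their edge to $x_s$. At limits take intersections. Some vertex $b$ is never picked. It travels along a branch until that branch leaves $T$. At that moment some colour has occurred infinitely often, and the corresponding vertices $x_s$ form a monochromatic clique.

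This argument uses only countable cliques. So we try to repeat it in a $T$-graph, letting $x_s$ send arrows with label $s$. Now $b$ has to receive an arrow from every $x_s$ on its branch. The branch depends on the colours of the edges at $b$, and these are not known before $b$ is chosen. We would therefore like $b$ to receive an arrow from all of the vertices $x_s$. By \eqref{eq:type} this requires $x_s$ and $x_{s'}$ to be non-adjacent whenever $s$ and $s'$ are incomparable. But the colouring may be such that every element of $A_s$ is adjacent to a vertex picked earlier on another branch.

The remedy is to let the earlier vertex decide. A typeset contains many elements which have the same lower neighbours, with the same colours on the edges to them. Call them twins. We select a long sequence of classes of twins, and arrange that different twins in one class are adjacent to different sets of later classes. The ramification is then carried out on the classes. After a class has been picked from $A_s$ we are still free to choose one of its twins, and we choose one whose later neighbours all lie in $A_s$. Vertices on different branches are then never adjacent.

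Section~\ref{sect:template} specifies the sets of later classes which a twin may have as its neighbours. Section~\ref{sect:twins} finds the classes in a saturated $T$-graph. Section~\ref{sect:basic} contains the ramification. It is done for colourings of $r$-element sets, so that it also yields the induction on $r$ in Section~\ref{sect:constru}.

\section{Elements with prescribed upper neighbours}\label{sect:template}

For Sections~\ref{sect:template}, \ref{sect:twins} and \ref{sect:basic} fix a label order $T$ and an infinite cardinal $\mu\geq|T|$. Put
\[
\kappa=2^\mu\qquad\text{and}\qquad\chi=2^\kappa .
\]
Then $\kappa^\mu=\kappa$, and the cofinality of $\kappa$ is larger than $\mu$. Fix a list $(g_l\mid l<\kappa)$ of the partial functions from $\kappa$ to $T$ with domain of size at most $\mu$, in which each of them occurs $\kappa$ times.

\begin{note}\label{note:guess}
For every partial function $g$ from $\kappa$ to $T$ with $|\dom(g)|\leq\mu$ there is a $b<\kappa$, larger than every element of $\dom(g)$, with $g_b=g$.
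\end{note}

\begin{defin}\label{defin:H}
Let $H$ be the set of triples $v=(i,t,L)$ with $i<\kappa$, $t\in T$ and $L\subseteq\{l\mid i<l<\kappa\}$ which satisfy:
\begin{enumerate}
\item[(a)] If $l\in L$, then $i\in\dom(g_l)$ and $g_l(i)=t$.
\item[(b)] If $j,l\in L$ and $j\in\dom(g_l)$, then $t\prec g_l(j)$.
\end{enumerate}
Call $i$ the {\em index}, $t$ the {\em label} and $L$ the {\em link} of $v$. The structure $\mathrm{H}$ has domain $H$. It has an arrow with label $t$ from $(i,t,L)$ to every element whose index lies in $L$, and it has no other arrows.
\end{defin}

Let $H_j$ be the set of elements with index $j$, and let $H_{<j}=\bigcup_{i<j}H_i$. Note that $|H|\leq\chi$. The set $H_j$ is not empty, as it contains $(j,t,\emptyset)$ for every $t\in T$. Its elements are pairwise non-adjacent, and they all receive the same arrows.

\begin{lem}\label{lem:Htype}
Let $v=(i,t,L)$ and $v'=(i',t',L')$ be elements of $H$, and let $j\in L\cap L'$. If there is an arrow from $v$ to $v'$, then $t\prec t'$.
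\end{lem}
\begin{proof}
Condition (a) for $v'$ gives $g_j(i')=t'$. Both $i'$ and $j$ lie in $L$. So condition (b) for $v$ gives $t\prec g_j(i')=t'$.
\end{proof}

\section{Twins}\label{sect:twins}

Let $\mathrm{U}$ be a $\chi$-saturated ordered $T$-graph. Let $2\leq r<\omega$, let $1\leq\lambda\leq\mu$, and let $c:[U]^r\to\lambda$ be any function.

\begin{lem}\label{lem:twins}
There is an embedding $h$ of\/ $\mathrm{H}$ into $\mathrm{U}$ with the following property. For every $j<\kappa$ and every $F\in[H_{<j}]^{r-1}$, the colour $c(h[F]\cup\{h(w)\})$ is the same for all $w\in H_j$.
\end{lem}
\begin{proof}
We define $h$ on $H_j$ by recursion on $j$. Suppose that $h$ embeds the restriction of $\mathrm{H}$ to $H_{<j}$, and put $A=h[H_{<j}]$. Then $|A|\leq\chi$. For every $v\in H_{<j}$ whose link contains $j$, let $p(h(v))$ be the label of $v$. Leave $p$ undefined elsewhere. Because $h$ is an embedding, Lemma~\ref{lem:Htype} shows that $p$ satisfies \eqref{eq:type}. So $\langle A\tr p\rangle$ is a type.

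Its typeset contains a set $Z$ of more than $2^\chi$ pairwise non-adjacent elements. Associate with $z\in Z$ the function
\[
[A]^{r-1}\to\lambda,\qquad E\mapsto c(E\cup\{z\}).
\]
There are at most $\lambda^\chi\leq2^\chi$ such functions. Hence one of them is associated with all elements of a set $Z'\subseteq Z$ of size $\chi$. Let $h$ map $H_j$ injectively into $Z'$.

The elements of $Z'$ lie above $A$, so they send no arrows to $A$. They receive from $A$ exactly the arrows given by $p$, and there are no arrows among them. Thus $h$ is still an embedding, and it has the required property at $j$. At limit stages take unions.
\end{proof}

Fix such an embedding $h$. For $F\in[H_{<j}]^{r-1}$ denote the common colour by $\bar c(F,j)$.

\section{A basic partition theorem}\label{sect:basic}

We keep the notation of Sections~\ref{sect:template} and \ref{sect:twins}.

A {\em history} $s$ consists of an ordinal $\len(s)$, its {\em length}, and a function from $[\len(s)]^{r-1}$ to $\lambda$, which is also denoted by $s$. For $\xi\leq\len(s)$ the {\em restriction} $s\res\xi$ is the history of length $\xi$ which agrees with $s$ on $[\xi]^{r-1}$. We then say that $s$ {\em extends} $s\res\xi$, and {\em properly} so if $\xi<\len(s)$. If $r=2$, a history is just a sequence of colours.

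\begin{thm}\label{thm:basic}
Let $S$ be a non-empty set of at most $\mu$ histories which is closed under restrictions. Let $\tau:S\to T$ satisfy $\tau(s)\prec\tau(s')$ whenever $s'$ properly extends $s$. Then there are a history $s$, say of length $\gamma$, and elements $x_\xi\in U$ for $\xi\leq\gamma$, such that:
\begin{enumerate}
\item $s\notin S$, but $s\res\xi\in S$ for all $\xi<\gamma$.
\item $x_\xi\arr{\tau(s\res\xi)}x_\eta$ for all $\xi<\eta\leq\gamma$.
\item $c(\{x_\xi\mid\xi\in e\}\cup\{x_\eta\})=s(e)$ for all $e\in[\gamma]^{r-1}$ and all $\eta$ with $\max(e)<\eta\leq\gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $S^+$ be the set of histories all of whose proper restrictions are in $S$. Note that $S\subseteq S^+$. By recursion on the length we define a set $A_s\subseteq\kappa$ for every $s\in S^+$, and an element $v_s=(i_s,\tau(s),L_s)$ of $H$ for every $s\in S$ with $A_s\neq\emptyset$.

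Let $A_s$ be the set of all $l<\kappa$ for which:
\begin{enumerate}
\item[(i)] For every $\xi<\len(s)$ the element $v_{s\res\xi}$ is defined, and $l\in L_{s\res\xi}$.
\item[(ii)] $\bar c(\{v_{s\res\xi}\mid\xi\in e\},l)=s(e)$ for every $e\in[\len(s)]^{r-1}$.
\end{enumerate}
In particular $A_s=\kappa$ if $s$ has length $0$. If $s\in S$ and $A_s\neq\emptyset$, put $i_s=\min(A_s)$. Let $L_s$ be the set of all $l\in A_s\setminus\{i_s\}$ for which:
\begin{enumerate}
\item[(iii)] $i_s\in\dom(g_l)$ and $g_l(i_s)=\tau(s)$.
\item[(iv)] $\tau(s)\prec g_l(j)$ for every $j\in\dom(g_l)\cap(A_s\setminus\{i_s\})$.
\end{enumerate}
Items (iii) and (iv) imply conditions (a) and (b) of Definition~\ref{defin:H}. Hence $v_s\in H$. If $s'\in S^+$ properly extends $s$ and $A_{s'}\neq\emptyset$, then $v_s$ is defined and
\begin{equation}\label{eq:nested}
A_{s'}\subseteq L_s\subseteq A_s\setminus\{i_s\}.
\end{equation}
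So for $l$ as in (i), the indices $i_{s\res\xi}$ increase strictly with $\xi$ and stay below $l$. This shows that the colour in (ii) is defined.

\smallskip
\noindent
Claim 1: If $A_s\cap A_{s'}\neq\emptyset$, then one of $s$ and $s'$ extends the other.

Let $l\in A_s\cap A_{s'}$. We prove $s\res\xi=s'\res\xi$ by induction on $\xi$, up to the smaller of the two lengths. This is clear at $0$ and at limits. Suppose that it holds for $\xi$ and that both lengths exceed $\xi$. Then $v_{s\res\eta}=v_{s'\res\eta}$ for all $\eta\leq\xi$. By (ii), applied to $l$, the histories $s$ and $s'$ agree on $[\xi+1]^{r-1}$. This proves Claim~1.

\smallskip
\noindent
Claim 2: If $v_{s'}$ is defined and $i_{s'}\in A_s$, then $s'$ extends $s$.

As $i_{s'}\in A_s\cap A_{s'}$, Claim 1 applies. If $s$ properly extended $s'$, then $i_{s'}\notin A_s$ by \eqref{eq:nested}. This proves Claim 2.

\smallskip
By Claim 2 the map $s\mapsto i_s$ is injective. We can therefore define a partial function $g$ from $\kappa$ to $T$ by
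\[
g(i_s)=\tau(s)\qquad\text{for all $s$ for which $v_s$ is defined.}
\]
Its domain has at most $\mu$ elements. By Note~\ref{note:guess} there is a $b<\kappa$, larger than every $i_s$, with $g_b=g$.

\smallskip
\noindent
Claim 3: If $s\in S$ and $b\in A_s$, then $b\in L_s$.

Here $v_s$ is defined, $b\neq i_s$, and (iii) holds for $l=b$. For (iv) let $j\in\dom(g_b)\cap(A_s\setminus\{i_s\})$. Then $j=i_{s'}$ for some $s'\neq s$. By Claim 2 the history $s'$ properly extends $s$. Hence $\tau(s)\prec\tau(s')=g_b(j)$. This proves Claim 3.

\smallskip
We now construct histories $s_\xi\in S^+$ of length $\xi$, each extending the earlier ones, with $b\in A_{s_\xi}$. Start with the history of length $0$. Suppose that $s_\xi\in S$. Then $b\in L_{s_\xi}$ by Claim 3. Define
\[
s_{\xi+1}(e)=\bar c(\{v_{s_\eta}\mid\eta\in e\},b)\qquad\text{for $e\in[\xi+1]^{r-1}$.}
\]
This history extends $s_\xi$, because $b\in A_{s_\xi}$, and we have $b\in A_{s_{\xi+1}}$. At a limit take the union of the earlier histories. Conditions (i) and (ii) for $b$ pass to the union.

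Since $S$ is a set, there is a first $\gamma$ with $s_\gamma\notin S$. Put $s=s_\gamma$. Then item (1) holds. Let $w_\xi=v_{s\res\xi}$ for $\xi<\gamma$, let $w_\gamma$ be any element of $H_b$, and put $x_\xi=h(w_\xi)$. For every $\eta\leq\gamma$ the index of $w_\eta$ lies in $A_{s\res\eta}$. So (i) gives item (2), and (ii) gives item (3).
\end{proof}

\section{Constructing a monochromatic clique}\label{sect:constru}

When Theorem~\ref{thm:basic} is applied to a colouring of edges, we first extend that colouring arbitrarily to all $r$-element sets.

\subsection{Proof of Theorem \ref{thm:graphs}}

Let $c$ be a colouring of the edges of $\mathrm{U}$ with $\lambda$ colours. Apply Theorem~\ref{thm:basic} with $r=2$, with $S=S(\alpha,\lambda)$ and with the given increasing function as $\tau$. We obtain a sequence $s:\gamma\to\lambda$ and an increasing clique $(x_\xi\mid\xi\leq\gamma)$ in which $c(\{x_\xi,x_\eta\})=s(\xi)$ for all $\xi<\eta$. Because $s\notin S(\alpha,\lambda)$, the sequence $s$ is constant on a set $E\subseteq\gamma$ of order type $\alpha$. Then $\{x_\xi\mid\xi\in E\}\cup\{x_\gamma\}$ is a monochromatic clique of order type $\alpha+1$. \qed

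\subsection{From $(r-1)$-graphs to $r$-graphs}

\begin{lem}\label{lem:stepup}
Let $r\geq3$, and let $\mathrm{K}$ be a non-empty ordered $(r-1)$-graph with $\mathrm{K}\to(\alpha)^{r-1}_\lambda$. There is an ordered $r$-graph $\mathrm{G}$ such that:
\begin{enumerate}
\item $\mathrm{G}\to(\alpha+1)^r_\lambda$.
\item If $C$ is a clique of\/ $\mathrm{G}$ with at least $r$ elements, then $\mathrm{K}$ has a clique with the order type of $C^-$. Here $C^-$ is $C$ without its last element, if there is one.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the domain of $\mathrm{K}$ is an ordinal $\delta$. Let $S$ be the set of all histories of length less than $\delta$, for the given $r$ and $\lambda$. Let $\mu$ be an infinite cardinal which is at least $|\delta|$, $|S|$ and $\lambda$. Let $\mathrm{U}$ be a $2^{2^\mu}$-saturated ordered $\delta$-graph, as provided by Lemma~\ref{lem:saturated}. The $r$-graph $\mathrm{G}$ has domain $U$. Its edges are the $r$-element cliques $D$ of $\mathrm{U}$ for which the set of labels $\ell_D[D^-]$ is an edge of $\mathrm{K}$.

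For item (2), any two elements of $C$ lie in an edge of $\mathrm{G}$. Hence $C$ is a clique of $\mathrm{U}$. Any $r-1$ elements of $C^-$ form an edge of $\mathrm{G}$ together with a later element of $C$. So their values under $\ell_C$ form an edge of $\mathrm{K}$. By Lemma~\ref{lem:cliques} the clique $\ell_C[C^-]$ of $\mathrm{K}$ has the order type of $C^-$.

For item (1), let $c$ be a colouring of the edges of $\mathrm{G}$. Apply Theorem~\ref{thm:basic} with $\tau=\len$. The resulting history $s$ has length $\delta$, and $x_\xi\arr{\xi}x_\eta$ for all $\xi<\eta\leq\delta$. The function $s$ colours the edges of $\mathrm{K}$. Let $E$ be a clique of $\mathrm{K}$ of order type $\alpha$ whose edges all have the same colour $\nu$. Every $r$-element subset of $\{x_\xi\mid\xi\in E\}\cup\{x_\delta\}$ has the form
\[
\{x_\xi\mid\xi\in e\}\cup\{x_\eta\}\qquad\text{with $e\in[E]^{r-1}$ and $\eta>\max(e)$.}
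\]
This set is a clique of $\mathrm{U}$ whose set of labels is $e$. So it is an edge of $\mathrm{G}$, and its colour is $s(e)=\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:EH}}

\begin{lem}\label{lem:nochain}
Let $\theta$ be an infinite cardinal and let $1\leq\alpha<\theta^+$. Then $S(\alpha,\theta)$ has at most $2^\theta$ elements, all of length less than $\theta^+$. It has no chain of size $\theta^+$.
\end{lem}
\begin{proof}
The domain of a member is the union of $\theta$ sets of size at most $\theta$. This gives the first assertion. The union of a chain of size $\theta^+$ would be a function from $\theta^+$ to $\theta$ all of whose proper restrictions lie in $S(\alpha,\theta)$. Such a function takes some value $\theta^+$ times. The first $\alpha$ occurrences of that value are bounded in $\theta^+$, a contradiction.
\end{proof}

Fix $\alpha$ with $1\leq\alpha<\theta^+$, and let $T=S(\alpha,\theta)$. By Lemmas~\ref{lem:cliques} and \ref{lem:nochain}, no $T$-graph has a clique of size $\theta^+$. The identity is a strictly increasing function from $S(\alpha,\theta)$ to $T$. So Lemma~\ref{lem:saturated} and Theorem~\ref{thm:graphs} give an ordered $T$-graph $\mathrm{U}$ with $\mathrm{U}\to(\alpha+1)^2_\theta$. Applying Lemma~\ref{lem:stepup} $r-2$ times, we obtain an ordered $r$-graph $\mathrm{G}_\alpha$ without cliques of size $\theta^+$ which satisfies $\mathrm{G}_\alpha\to(\alpha)^r_\theta$.

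Let $\mathrm{G}$ be the disjoint union of the $r$-graphs $\mathrm{G}_\alpha$, placed one after the other. A clique with at least $r$ elements lies in a single $\mathrm{G}_\alpha$. So $\mathrm{G}$ has no clique of size $\theta^+$. Given a colouring of $\mathrm{G}$, choose for every $\alpha$ a colour which has a clique of order type $\alpha$. One of the $\theta$ colours is chosen for unboundedly many $\alpha<\theta^+$. This proves Theorem~\ref{thm:main}.

For Corollary~\ref{cor:EH} let $T=S(\omega,\omega)$, and let $\mathrm{U}$ be as above. By Fact~\ref{fact:homog} the structure $\mathrm{U}$ lies in a homogeneous $T$-graph $\mathrm{M}$. Being a $T$-graph, $\mathrm{M}$ has no uncountable clique. If its edges are covered by countably many graphs, colour each edge by the first graph containing it. Already $\mathrm{U}$ contains an infinite monochromatic clique. \qed

\subsection{Proof of Theorem \ref{thm:restrictedER}}\label{subsect:ER}

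Since $\beta\to(\alpha)^1_\lambda$, every member of $S(\alpha,\lambda)$ has length less than $\beta$. So the length is a strictly increasing function from $S(\alpha,\lambda)$ to $\beta$. By Theorem~\ref{thm:graphs} every sufficiently saturated ordered $\beta$-graph $\mathrm{U}$ satisfies $\mathrm{U}\to(\alpha+1)^2_\lambda$. By Lemma~\ref{lem:cliques} it has no clique of order type $\beta+2$. This is the case $r=2$.

For $r\geq3$ apply Lemma~\ref{lem:stepup} to the $(r-1)$-graph $\mathrm{K}$ given by induction. Item (1) of the Lemma gives the partition relation. By item (2), a clique of order type $\beta+r$ would yield a clique of $\mathrm{K}$ of order type $\beta+(r-1)$. \qed

\section{Necessary conditions}\label{sect:necess}

\begin{lem}\label{lem:labels}
Let $\alpha\geq1$, and let $\mathrm{U}$ be an ordered $T$-graph with $\mathrm{U}\to(\alpha+1)^2_\lambda$. Then every function $f:T\to\lambda$ is constant on some chain of order type $\alpha$.
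\end{lem}
\begin{proof}
Give every edge with label $t$ the colour $f(t)$. Let $C$ be a monochromatic clique of order type $\alpha+1$. By Lemma~\ref{lem:cliques} the set $\ell_C[C^-]$ is a chain of order type $\alpha$, and $f$ is constant on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
The condition $\beta\to(\alpha)^1_\lambda$ is necessary by Lemma~\ref{lem:labels}. That it is sufficient was shown in Subsection~\ref{subsect:ER}.
\end{proof}

The next observation is classical. It applies to all graphs.

\begin{lem}\label{lem:chromatic}
If a graph has chromatic number at most $2^\theta$, then its edges can be coloured with $\theta$ colours so that no triangle is monochromatic.
\end{lem}
\begin{proof}
Assign to the vertices functions from $\theta$ to $2$, so that adjacent vertices receive different functions. Colour an edge with the first place at which the two functions differ. Every colour class is bipartite.
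\end{proof}

Hence a graph as in Theorem~\ref{thm:main} has more than $2^\theta$ vertices. A tree without chains of size $\theta^+$ has at most $\theta^+\leq2^\theta$ levels, so Lemma~\ref{lem:chromatic} applies to its comparability graph. It also applies to every graph which maps homomorphically into that comparability graph. For this reason the labels of a $T$-graph have to be carried by its edges. Labels on the vertices would not do.

\section{Examples}\label{sect:examples}

\begin{example}\label{ex:size}
Let $T=S(\omega,\omega)$. In Theorem~\ref{thm:graphs} we can take $\mu=\beth_1$, and hence $\chi=\beth_3$. The graph constructed in Lemma~\ref{lem:saturated} then has $\beth_4^+$ vertices, and it answers the question of Erd\H{o}s and Hajnal. By Lemma~\ref{lem:chromatic}, at least $\beth_1^+$ vertices are needed.
\end{example}

\begin{example}\label{ex:omega1}
By Sierpi\'nski's colouring, the complete graph on $\aleph_1$ vertices has an edge colouring with two colours and no uncountable monochromatic clique. Now let $\mathrm{U}$ be a sufficiently saturated ordered $\omega_1$-graph. Its cliques have order type at most $\omega_1+1$, so each of them has such a colouring. Nevertheless $\mathrm{U}\to(\omega_1+1)^2_\omega$ by Theorem~\ref{thm:iff}.
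\end{example}

\begin{example}\label{ex:limit}
Let $\mathrm{U}$ be an $S(\alpha,\theta)$-graph, where $1\leq\alpha<\theta^+$. Colour every edge with the length of its label. This uses at most $\theta^+$ colours, and by Definition~\ref{defin:Tgraph} no triangle is monochromatic. So for the graphs constructed here, the number of colours in Theorem~\ref{thm:main} cannot be increased.
\end{example}

For infinite cliques, the following part of the question of Erd\H{o}s and Hajnal is left.

\begin{problem}\label{prob:open}
Let $\aleph_0\leq\theta<\lambda$. Does ZFC prove that there is a graph without cliques of size $\theta^+$ in which every edge colouring with $\lambda$ colours has a monochromatic clique of size $\theta$?
\end{problem}

\end{document}
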